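\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Af}{\mathbb{A}^1}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\cl}{\mathrm{cl}}
\let\la\lambda
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\re}{Re}
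\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{structure}{Structure theorem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Algebraic variations of noncommutative Hodge structure]{A structure theorem for algebraic variations of noncommutative Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D07, 32C38, 32S40, 34M40}
\keywords{Laplace transformation, $tt^*$ equations, twistor $\cD$-module, irregular Hodge module, Hodge locus}

\begin{abstract}
We prove that a polarized variation of noncommutative Hodge structure on a quasi-projective variety, whose canonical coordinates are algebraic functions, is the Laplace transform of a polarized complex Hodge module, up to constant tensor factors. In particular, a simple pure twistor $\cD$-module on a projective variety is an irregular Hodge module as soon as it is integrable. We also show that the loci of Hodge classes of such variations are algebraic.
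\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The proofs by D.\,Guzzetti \cite{Guz21} and C.\,Sabbah \cite{Sab21} of the theorem of Cotti, Dubrovin and Guzzetti \cite{CDG19} rest on one property of the isomonodromic family under study: it is the Laplace transform of a family with regular singularities. The same property is the main source of Hodge theory for irregular connections. By results of Sabbah \cite{Sab08,Sab18} and T.\,Mochizuki \cite{Moc11a,Moc15}, the Laplace transform $\cF\cN$ of a polarized Hodge module $\cN$ on $X\times\Af$ is, on a dense open subset of $X$, a polarized variation of noncommutative Hodge structure. In other words, it is a solution of the $tt^*$ equations of Cecotti and Vafa \cite{CV91,Her03,KKP08}.

These equations have many other solutions locally. We prove that, in algebraic families, the Laplace transformation produces all of them, up to constant factors. The definitions are recalled in Section \ref{sec:connection}. A variation comes with a harmonic bundle and with an endomorphism $U$, whose eigenvalues are the canonical coordinates. We assume neither a real structure, nor that $U$ is semisimple, nor anything about the formal type of the fibres.

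\begin{structure}
Let $X$ be a smooth connected quasi-projective variety, and let $V$ be a polarized variation of complex noncommutative Hodge structure on $X$. Assume that the coefficients of the characteristic polynomial of $U$ are regular functions on $X$. Then there exist simple polarized complex Hodge modules $\cN_1,\dots,\cN_k$ on $X\times\Af$, and constant variations $H_1,\dots,H_k$, such that
\[
V\simeq\bigoplus_{i=1}^k\cF\cN_i\otimes H_i.
\]
If the harmonic bundle underlying $V$ is irreducible, then $V\simeq\cF\cN$ for a simple polarized complex Hodge module $\cN$.
\end{structure}

The constant factors cannot be omitted, and the statement is false on a disc (Remark \ref{rem:examples}).

The closest earlier results are the following. On a compact K\"ahler manifold, such a variation is built from classical variations of Hodge structure \cite[Cor.\,7.2.8]{Sab05}. C.\,Hertling and C.\,Sevenheck \cite[Th.\,6.2]{HS10} extended this to tame variations on quasi-projective varieties, proving a conjecture of Sabbah. In both cases the canonical coordinates are constant, and the structure theorem is the corresponding statement in the wild case. In that case, Sabbah \cite{Sab18} singled out the irregular Hodge modules among integrable twistor $\cD$-modules by a rescalability condition. He verified this condition for rigid irreducible modules on $\PP^1$ by means of the Katz--Deligne--Arinkin algorithm \cite[Th.\,0.7]{Sab18}. Mochizuki \cite{Moc25} proved that the objects which are rescalable at $0$ and at $\infty$ come from exponential Hodge modules. Here rescalability is a conclusion: it holds for every simple pure twistor $\cD$-module which is integrable, in any dimension (Corollary \ref{cor:twistor}).

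The proof goes as follows.
\begin{itemize}
\item
Multiplying exponential factors by a positive number, without changing the Stokes data, is a deformation studied in \cite[\S4.5]{Moc11a} for good meromorphic flat bundles. Through the irregular Riemann--Hilbert correspondence it extends to all holonomic modules, it commutes with direct images, and its fixed points are the regular modules. This gives a criterion for a connection on $X\times\Gm$ to be the Laplace transform of a regular module (Section \ref{sec:criterion}).
\item
A variation $V$ defines a connection $G$ on $X\times\Gm$. After splitting off constant factors, the fibres of $G$ are simple, and $G$ satisfies the criterion (Section \ref{sec:connection}). This produces a simple regular holonomic module $N$.
\item
The module $N$ has a harmonic metric. We show that multiplying its Higgs field by a number of modulus one changes its Laplace transform only by a Kummer twist of bounded order. C.\,Simpson's fixed point argument \cite{Sim92} then shows that $N$ underlies a Hodge module (Section \ref{sec:proof}).
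\item
In the irreducible case it follows that the fibres of $V$ are of exponential type, which is an axiom in \cite{KKP08}, and that their monodromy has eigenvalues of modulus one. The same methods extend the theorem of Cattani, Deligne and Kaplan \cite{CDK95} on Hodge loci to all algebraic variations with an integral structure (Section \ref{sec:applications}).
\end{itemize}
The results on twistor $\cD$-modules that we use are stated in Appendix \ref{app}.

\section{A criterion for being the Laplace transform of a regular module}\label{sec:criterion}

Varieties are smooth, connected and quasi-projective over $\CC$ unless otherwise stated, and $\cD$-modules are algebraic. A \emph{connection} is an algebraic vector bundle with an integrable connection, with no condition at infinity. We set $\rE^f=(\cO,\rd+\rd f)$.

\begin{proposition}\label{prop:rho}
For each variety $Y$ there are auto-equivalences $\rho_\sigma$ $(\sigma>0)$ of $\mathsf D^{\mathrm b}_{\mathrm{hol}}(\cD_Y)$, with $\rho_\sigma\rho_{\sigma'}\simeq\rho_{\sigma\sigma'}$, which have the following properties.
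\begin{enumerate}
\item
They commute with direct images $f_+$, inverse images $f^*$ and tensor products, and they do not change the complex of holomorphic solutions. They preserve holonomic modules, connections and supports.
\item
We have $\rho_\sigma\rE^f\simeq\rE^{\sigma f}$. Let $M$ be a connection which is good along the boundary of a normal crossing compactification. Then $\rho_\sigma M$ is the good connection with the same local system and the same Stokes filtrations, each irregular value $a$ being replaced with $\sigma a$.
\item
Fix $\sigma\neq1$. A holonomic module $M$ is regular if and only if $\rho_\sigma M\simeq M$.
\end{enumerate}
\end{proposition}

\begin{proof}
The enhanced solution functor $\Sol^{\mathrm E}$ is an anti-equivalence from $\mathsf D^{\mathrm b}_{\mathrm{hol}}(\cD_Y)$ to the category of algebraic $\CC$-constructible enhanced ind-sheaves on $Y$ \cite{DK16,Ito23}. Up to shifts, it transforms $f_+$, $f^*$ and $\otimes$ into $\mathrm Ef_{!!}$, $\mathrm Ef^{-1}$ and convolution. Its composition with sheafification is the usual solution functor.

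Enhanced ind-sheaves live on $Y\times\RR$, on which we let $\sigma$ act by $(y,s)\mapsto(y,\sigma s)$. This action commutes with the three operations and with sheafification. It fixes the objects coming from constructible sheaves on $Y$, and it sends the exponential object $\EE^\varphi$ to $\EE^{\sigma\varphi}$. Now $\CC$-constructibility means that, on suitable modifications and ramified coverings of the strata of a stratification, the cohomology objects are sectorially sums of objects $\EE^{\re a}$, where $a$ runs through a good set of irregular values. The action preserves this condition, and so defines $\rho_\sigma$.

Whether a holonomic complex is a module, or a connection, can be read on its solution complex, and so can its support. This gives (1). If $M$ is good, $\Sol^{\mathrm E}(M)$ is glued from the sectorial sums by the Stokes matrices, which the action does not change. This gives (2).

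If $M$ is regular, $\Sol^{\mathrm E}(M)$ comes from a constructible sheaf, so $M$ is fixed. Conversely, assume that $\rho_\sigma M\simeq M$. The cohomology modules of the inverse image of $M$ on any smooth curve are fixed as well. By (2), their exponential factors at any point of the completed curve form a finite set which is stable under multiplication by $\sigma$. These factors are therefore zero, and $M$ is regular by the curve criterion \cite[Th.\,6.1.6]{HTT08}.
\end{proof}

Let $q$ and $p$ be the projections of $X\times\Af_t\times\Af_\tau$ to $X\times\Af_t$ and $X\times\Af_\tau$. The Laplace transformation
\[
\rF N=p_+(q^*N\otimes\rE^{-t\tau})
\]
is an exact equivalence between the categories of holonomic modules on $X\times\Af_t$ and on $X\times\Af_\tau$. The module $\rF N$ is supported on $\tau=0$ if and only if $N$ is pulled back from $X$. We set $m_a(x,\tau)=(x,a\tau)$ for $a\in\CC^*$. Proposition \ref{prop:rho} gives
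\begin{equation}\label{eq:commute}
\rho_\sigma\rF N\simeq p_+(q^*\rho_\sigma N\otimes\rE^{-\sigma t\tau})\simeq m_\sigma^*\,\rF(\rho_\sigma N).
\end{equation}

If $G$ is a connection on $X\times\Gm$, we write $G_\tau$ for its restriction to $X\times\{\tau\}$ and $G|_x$ for its restriction to $\{x\}\times\Gm$. A connection on $\Gm$ and its pullback to $X\times\Gm$ are denoted by the same letter.

\begin{lemma}\label{lem:fibres}
Let $G$ and $G'$ be connections of rank $r$ on $X\times\Gm$. Assume that $G_\tau$ and $G'_\tau$ are simple and isomorphic for infinitely many $\tau$, and that $\det G|_x\simeq\det G'|_x$ for some $x$. Then $G'\simeq G\otimes\ell$, where $\ell=(\cO,\rd+\frac kr\frac{\rd\tau}\tau)$ for some integer $k$.
\end{lemma}

\begin{proof}
The direct image of $G^\vee\otimes G'$ on $\Gm$ is a holonomic complex. On a dense open subset $B$ its cohomology modules are connections, and their formation commutes with restriction to points. In particular the horizontal morphisms along $X$ form a connection $\ell$ on $B$, with fibres $\Hom(G_\tau,G'_\tau)$. By assumption, $\ell$ has rank one and the evaluation morphism $G\otimes\ell\to G'$ is an isomorphism on some fibre. It is thus an isomorphism on $X\times B$.

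Since $\ell$ is a subconnection of $(G^\vee\otimes G')|_x$ over $B$, it extends to $\Gm$, and the isomorphism extends with it. Taking determinants on $\{x\}\times\Gm$ shows that $\ell^{\otimes r}$ is trivial. Hence $\ell$ has the stated form.
\end{proof}

\begin{theorem}\label{th:criterion}
Let $G$ be a connection on $X\times\Gm$. Assume that
\begin{enumerate}
\item $G_1$ is simple, and $G_\sigma\simeq\rho_\sigma G_1$ for all $\sigma>0$;
\item $\det G|_x\simeq(\cO,\rd+b\,\rd\tau/\tau-c\,\rd\tau)$ for some $x\in X$ and some $b,c\in\CC$.
\end{enumerate}
Then $G$ is the restriction to $X\times\Gm$ of $\rF N$, for a simple regular holonomic module $N$ on $X\times\Af$.
\end{theorem}

\begin{proof}
Let $r$ be the rank of $G$. For $\tau>0$ we have
\[
(\rho_2G)_\tau\simeq\rho_2G_\tau\simeq G_{2\tau}=(m_2^*G)_\tau,
\]
and these connections are simple. By (2), the determinants of $\rho_2G$ and $m_2^*G$ are isomorphic on $\{x\}\times\Gm$. Lemma \ref{lem:fibres} gives $\rho_2G\simeq m_2^*G\otimes\ell$, where $\ell$ is fixed by $\rho_2$ and by $m_2^*$, and $\ell^{\otimes r}$ is trivial. Iterating $r$ times, we obtain $\rho_\sigma G\simeq m_\sigma^*G$ for $\sigma=2^r$.

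The connection $G$ is simple, since $G_1$ is. Let $\overline G$ be its minimal extension, that is, the unique simple holonomic module on $X\times\Af_\tau$ which extends it. By uniqueness, $\rho_\sigma\overline G\simeq m_\sigma^*\overline G$. Write $\overline G=\rF N$. Then $N$ is simple, and \eqref{eq:commute} gives $\rho_\sigma N\simeq N$. By Proposition \ref{prop:rho}(3), $N$ is regular.
\end{proof}

\section{The connection attached to an algebraic variation}\label{sec:connection}

Let $\cE=(E,D,\theta,h)$ be a harmonic bundle on $X$, with unitary connection $D=D'+D''$ and Higgs field $\theta$. A \emph{polarized variation of complex noncommutative Hodge structure}, or \emph{variation} for short, is a triple $V=(\cE,U,Q)$, where $U$ and $Q$ are $C^\infty$ endomorphisms of $E$, $Q$ is self-adjoint, and the connection
\begin{equation}\label{eq:nabla}
\nabla=D+z^{-1}\theta+z\theta^\dagger+\bigl(z^{-1}U-Q-zU^\dagger\bigr)\frac{\rd z}z
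\end{equation}
on $X\times\CC^*_z$ is flat. Flatness amounts to
\begin{equation}\label{eq:CV}
[\theta,U]=0,\qquad D''U=0,\qquad D'U-[\theta,Q]+\theta=0,\qquad D'Q+[\theta,U^\dagger]=0.
\end{equation}
This is a polarized variation of integrable twistor structure of weight $0$ in the sense of \cite[Chap.\,7]{Sab05}. With a real structure, it is a pure polarized variation of TERP structures \cite{Her03}.

A \emph{constant} variation is a Hermitian vector space with an endomorphism $U$ and a self-adjoint endomorphism $Q$. On a tensor product, $U$ and $Q$ act by the Leibniz rule. We call a variation \emph{classical} if $U=0$ and $Q$ has integral eigenvalues. It is then a polarized complex variation of Hodge structure of weight $0$, with $Q=p$ on $E^{p,-p}$. We call $V$ \emph{algebraic} if the coefficients of the characteristic polynomial of $U$ are regular functions on $X$.

The terminology on wild harmonic bundles and the functors $\Xi_\la$ are recalled in \S\ref{A:wild}.

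\begin{lemma}\label{lem:wild}
A variation $V$ is algebraic if and only if $\cE$ is wild. In that case $\cE$ has nilpotent residues.
\end{lemma}

\begin{proof}
We work on the dense open set where the joint generalized eigenspaces of $U$ and $\theta$ locally form subbundles. Let $\Pi$ be the projector on one of them, of rank $k$, with eigenvalues $u$ and $\omega$. It commutes with $U$ and $\theta$, and $D'\Pi$ is off-diagonal with respect to $\Pi$. Hence $\tr(\Pi[\theta,Q])=0$ and $\tr(\Pi D'U)=k\,\rd u$. The third equation of \eqref{eq:CV} gives $\omega=-\rd u$.

So the eigenvalues of $\theta$ are the forms $-\rd u_j$, where the $u_j$ are the eigenvalues of $U$. If the $u_j$ are algebraic, the spectral cover of $\theta$ is algebraic, and the forms $\rd u_j$ have no residue. Conversely, if $\cE$ is wild, the $\rd u_j$ have moderate growth at infinity, and so do the $u_j$. Their symmetric functions are holomorphic on $X$ with moderate growth, hence regular.
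\end{proof}

Let $V$ be algebraic. For $|\tau|=1$, we denote by $\cE(\tau)$ the harmonic bundle $(E,D,\tau\theta,h)$. It has nilpotent residues, so it is purely imaginary. Let $G$ be the algebraic connection on $X\times\Gm$ which is attached to $\nabla$ by \S\ref{A:integrable}, in the coordinate $\tau=1/z$. Thus
\begin{equation}\label{eq:Gtau}
G_\tau=\Xi_{1/\tau}\cE\quad(\tau\in\CC^*),\qquad G_\tau=\Xi_1\cE(\tau)\quad(|\tau|=1).
\end{equation}

\begin{lemma}\label{lem:G}
We have $G_\sigma\simeq\rho_\sigma G_1$ for all $\sigma>0$. For $x\in X$, we have
\[
\det G|_x\simeq(\cO,\rd+b\,\rd\tau/\tau-c\,\rd\tau),\quad\text{with }b=\tr Q_x\in\RR\text{ and }c=\tr U_x.
\]
\end{lemma}

\begin{proof}
Choose a compactification $\overline X$ on which $\cE$ is good, with boundary $\partial X$. By \S\ref{A:integrable}, $G$ is good along $\partial X\times\Gm$, with irregular values $\tau a$, where $a$ runs through the irregular values of $\theta$. The Stokes order on these values does not change when $\tau$ is multiplied by a positive number. Parallel transport from $\tau=1$ to $\tau=\sigma$ therefore identifies the local systems of $G_1$ and $G_\sigma$, together with their Stokes filtrations. Proposition \ref{prop:rho}(2) gives the first assertion.

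On $\{x\}\times\CC_z$, the determinant of \eqref{eq:nabla} is $\rd+(c/z-b-\bar cz)\,\rd z/z$. The last term is removed by the entire gauge transformation $e^{\bar cz}$, and the resulting connection is regular at $z=\infty$. It is thus $\det G|_x$.
\end{proof}

Let $A=\End(\cE)$ be the algebra of $D$-parallel endomorphisms which commute with $\theta$ and $\theta^\dagger$. It is a finite-dimensional $C^*$-algebra, and it reduces to $\CC$ exactly when $\cE$ is irreducible. For irreducible $\cE$, the next lemma is the uniqueness statement of \cite[Rem.\,0.6(4)]{Sab18}.

\begin{lemma}\label{lem:unique}
If $(\cE,U,Q)$ and $(\cE,U',Q')$ are variations with the same wild harmonic bundle, then $U-U'$ and $Q-Q'$ belong to $A$.
\end{lemma}

\begin{proof}
By \S\ref{A:integrable}, both connections are meromorphic on the family $(\Xi_z\cE)_z$, which depends only on $\cE$. Their difference
\[
z^{-1}(U-U')-(Q-Q')-z(U-U')^\dagger
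\]
is therefore, for each $z$, an endomorphism of the algebraic connection $\Xi_z\cE$. For $|z|=1$, this connection is $\Xi_1\cE(1/z)$. By \S\ref{A:twistor}, its endomorphism algebra is $\End(\cE(1/z))=A$. Taking three values of $z$ gives the result.
\end{proof}

\begin{proposition}\label{prop:decomposition}
An algebraic variation $V$ is isomorphic to $\bigoplus_iV_i\otimes H_i$, where the $H_i$ are constant and the $V_i$ are algebraic variations with irreducible harmonic bundles.
\end{proposition}

\begin{proof}
Write $\cE=\bigoplus_i\cE_i\otimes H_i$, with the $\cE_i$ irreducible and pairwise non-isomorphic, so that $A=\prod_i\End(H_i)$. The equations \eqref{eq:CV} are real affine in $(U,Q)$, and they are preserved under conjugation by the unitary group of $A$. Averaging over this compact group gives a solution $(U_0,Q_0)$ which commutes with $A$. It is thus induced by a structure of variation $V_i$ on each $\cE_i$, and $V_i$ is algebraic by Lemma \ref{lem:wild}. By Lemma \ref{lem:unique}, $U-U_0$ and $Q-Q_0$ lie in $A$. They make each $H_i$ a constant variation, and $V=\bigoplus_iV_i\otimes H_i$.
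\end{proof}

\section{Proof of the structure theorem}\label{sec:proof}

We begin with a form of Simpson's argument \cite[Lem.\,4.1]{Sim92}.

\begin{lemma}\label{lem:Simpson}
Let $\cE$ be an irreducible, tame, purely imaginary harmonic bundle on a variety $Y$, and let $L^\la$ be the local system of $\Xi_\la\cE$. Assume that $L^\la$ takes only finitely many values up to isomorphism when $\la$ runs through a neighbourhood of $1$ in the unit circle. Then $\cE$ underlies a classical variation.
\end{lemma}

\begin{proof}
The character of $L^\la$ is continuous in $\la$, so it is constant on an arc around $1$. As $L^1$ is irreducible, we have $L^\la\simeq L^1$ on this arc. Let $\alpha$ be an eigenvalue of the residue of $\theta$ along a boundary component. By \S\ref{A:monodromy}, $\exp(4\pi\im(\alpha/\la))$ is the modulus of an eigenvalue of a local monodromy of $L^\la$. It thus takes finitely many values on the arc, which forces $\alpha=0$.

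Choose $\la$ in the arc, not a root of unity. The harmonic bundles $\cE$ and $\cE(1/\la)$ are tame and purely imaginary, and they have the same local system. By \S\ref{A:twistor} they are isomorphic. So there is a $D$-parallel unitary automorphism $g$ of $E$ with $g\theta=\la^{-1}\theta g$. Its eigenbundles $E_c$ are parallel and orthogonal, and $\theta$ maps $E_c$ to $E_{c/\la}\otimes\Omega^1$. By irreducibility, all eigenvalues have the form $c_0\la^p$ with $p\in\ZZ$. We set $U=0$, and $Q=p$ on $E_{c_0\la^p}$.
\end{proof}

By Proposition \ref{prop:decomposition}, it is enough to prove the structure theorem when $\cE$ is irreducible, and we now assume this. Let $r$ be its rank. By \eqref{eq:Gtau} and \S\ref{A:twistor}, $G_\tau$ is simple for $|\tau|=1$. Lemma \ref{lem:G} and Theorem \ref{th:criterion} provide a simple regular holonomic module $N$ on $X\times\Af$ such that
\[
\rF N|_{X\times\Gm}\simeq G.
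\]

Let $\cN$ be the tame purely imaginary twistor module with $\Xi_1\cN=N$. We pull it back to $X\times\Gm\times\Af$ and apply \S\ref{A:Laplace} with $S=X\times\Gm$ and $g=\tau$. We obtain a purely imaginary twistor module $\cG$ on $X\times\Gm$ such that
\begin{equation}\label{eq:Glambda}
\Xi_\la\cG\simeq m_{1/\la}^*G^\la,\qquad\text{where }G^\la:=\rF(\Xi_\la\cN)|_{X\times\Gm}.
\end{equation}
Since $\Xi_1\cG=G$ is a connection, $\cG$ is a wild harmonic bundle on the whole of $X\times\Gm$. Hence each $G^\la$ is a connection.

\begin{lemma}\label{lem:finite}
For $|\la|=1$, the connection $G^\la$ is simple, and it takes at most $r$ values up to isomorphism.
\end{lemma}

\begin{proof}
Let $|\tau|=1$. The restriction of $\cG$ to $X\times\{\tau\}$ and the harmonic bundle $\cE(\tau)$ are both purely imaginary, and $\Xi_1$ sends both to $G_\tau$. They are therefore isomorphic. Applying $\Xi_\la$, and using \eqref{eq:Glambda} and \eqref{eq:Gtau}, we find
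\[
G^\la_{\tau/\la}\simeq\Xi_\la\cE(\tau)=\Xi_{\la/\tau}\cE=G_{\tau/\la}.
\]
So $G^\la$ and $G$ have isomorphic simple fibres over the unit circle.

Fix $x\in X$. The restriction of $\det\cG$ to $\{x\}\times\Gm$ is the purely imaginary harmonic bundle attached to the connection $\rd+b\,\rd\tau/\tau-c\,\rd\tau$ of Lemma \ref{lem:G}. Since $b$ is real, this harmonic bundle is the unitary flat line bundle $\rd+b\,\rd\tau/\tau$ with the Higgs field $-c\,\rd\tau$. Its image under $\Xi_\la$ is
\[
\rd+b\,\rd\tau/\tau-c\,\rd\tau/\la.
\]
By \eqref{eq:Glambda}, it follows that $\det G^\la|_x\simeq\det G|_x$. Lemma \ref{lem:fibres} now gives $G^\la\simeq G\otimes\ell$, with $r$ possibilities for $\ell$.
\end{proof}

\begin{lemma}\label{lem:Hodge}
The twistor module $\cN$ underlies a polarized complex Hodge module.
\end{lemma}

\begin{proof}
Let $Y$ be the support of $N$. It dominates $X$, since $G$ has full support. Let $Y^o\subset Y$ be a smooth dense open subset on which $\cN$ is given by a harmonic bundle, and let $L^\la$ be the corresponding local systems on $Y^o$. The local system $L^1$ is irreducible, hence so is $L^\la$ for $\la$ close to $1$. For such $\la$, the module $\Xi_\la\cN$ has a unique simple constituent $N^\la$ with support $Y$, and its local system on $Y^o$ is $L^\la$.

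We claim that $N^\la$ is not pulled back from $X$ when $\la$ is close to $1$. This is clear if $Y\neq X\times\Af$. If $Y=X\times\Af$, then $L^1$ has nontrivial monodromy on a general line $\{x\}\times\Af$. Otherwise the simple regular module $N$ would be pulled back from $X$, and $G$ would be zero. By continuity, the monodromy of $L^\la$ on this line is nontrivial for $\la$ close to $1$, which proves the claim.

Let moreover $|\la|=1$. The module $\rF N^\la$ is a simple constituent of $\rF(\Xi_\la\cN)$, and it is not supported on $\tau=0$. As $G^\la$ is simple, $\rF N^\la$ is the minimal extension of $G^\la$. By Lemma \ref{lem:finite}, $N^\la$ takes finitely many values, and so does $L^\la$. By Lemma \ref{lem:Simpson}, the harmonic bundle of $\cN$ on $Y^o$ underlies a classical variation.
\end{proof}

\begin{proof}[End of the proof of the structure theorem]
We endow $\cN$ with the structure given by Lemma \ref{lem:Hodge}. By \S\ref{A:Laplace}, $\cF\cN$ is a polarized integrable twistor module on $X$. It is purely imaginary and $\Xi_1\cF\cN=G_1=\Xi_1\cE$. After multiplying the polarization by a positive constant, we thus have $\cF\cN=(\cE,U',Q')$ for some $U'$ and $Q'$. Since $\cE$ is irreducible, Lemma \ref{lem:unique} gives $U=U'+\gamma$ and $Q=Q'+\beta$, with $\gamma\in\CC$ and $\beta\in\RR$.

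It remains to remove these constants. The flat bundles \eqref{eq:nabla} of $V$ and of $\cF\cN$ are both identified with $G$, compatibly with their meromorphic structures along $z=0$ and along the boundary of $X$. The resulting isomorphism between them restricts, for $|z|=1$, to an automorphism of the simple connection $\Xi_z\cE$. It is therefore multiplication by a function of $z$. This function is meromorphic at $z=0$ and has logarithmic derivative $\pm(\gamma/z^2-\beta/z)$. Hence $\gamma=0$ and $\beta\in\ZZ$. Shifting the Hodge decomposition of $\cN$ by $(\beta,-\beta)$, we obtain $V\simeq\cF\cN$.
\end{proof}

\begin{remark}\label{rem:examples}
Let $H=\CC^2$, with
\[
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad Q=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The connection \eqref{eq:nabla} has slope $1/2$ at $z=0$, so it is not the Laplace transform of a regular module. This shows that constant factors are needed.

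Purity and polarization are open conditions. Hence rescaling $H$ by $z\mapsto z/\tau$ gives a variation on a small disc around $\tau=1$. Its endomorphism $U$ is nilpotent. Its Higgs field is nilpotent and nonzero, so that its harmonic bundle, of rank two, is irreducible. The structure theorem is therefore false on a disc.
\end{remark}

\section{Irregular Hodge modules and Hodge loci}\label{sec:applications}

\begin{corollary}\label{cor:twistor}
Let $\cT$ be a polarized integrable pure twistor $\cD$-module on a smooth projective variety $X$. Then $\cT\simeq\bigoplus_i\cF\cN_i\otimes H_i$, with $\cN_i$ and $H_i$ as in the structure theorem. If $\cT$ is simple as a twistor module, then $\cT\simeq\cF\cN$. In this case $\cT$ is an irregular Hodge module in the sense of \cite{Sab18}. In particular it is rescalable, and $\Xi_1\cT$ carries an irregular Hodge filtration.
\end{corollary}

\begin{proof}
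We can assume that $\cT$ has strict support $Z$. On a smooth dense open subset $Z^o$ of $Z$, it is a variation with wild harmonic bundle. This variation is algebraic by Lemma \ref{lem:wild}, so the structure theorem applies on $Z^o$. Let $\cN$ be the minimal extension to $X\times\Af$ of one of the resulting Hodge modules, and set $N=\Xi_1\cN$. An integrable twistor module with strict support is determined by its restriction to a dense open subset of this support. So it suffices to show that $\cF\cN$ has no direct summand supported on $W=Z\smallsetminus Z^o$.

Let $\rF_1M=\mathrm{pr}_+(M\otimes\rE^{-t})$, where $\mathrm{pr}:X\times\Af\to X$ is the projection. This is the derived restriction of $\rF M$ to $\tau=1$. If $M$ is regular holonomic, \eqref{eq:commute} shows that the finite set of supports of the constituents of $\rF M$ is stable under all the $m_\sigma$. None of these supports is then contained in $\tau=1$. Hence $\rF_1$ is exact on regular holonomic modules. It also commutes with local cohomology along $W$. As $N$ has no nonzero submodule supported on $W\times\Af$, the module $\rF_1N=\Xi_1\cF\cN$ has none supported on $W$, as required.

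The last assertions follow from \cite[Th.\,0.2 and 0.3]{Sab18}. By these results, irregular Hodge modules include the exponential twists of Hodge modules, are stable under projective direct images, and carry an irregular Hodge filtration.
\end{proof}

\begin{corollary}
Let $V$ be an algebraic variation with irreducible harmonic bundle, and let $x\in X$.
\begin{enumerate}
\item
The connection $\nabla$ on $\{x\}\times\CC_z$ is of exponential type: formally at $z=0$, and without ramification, it is a sum of terms $\rE^{-u/z}\otimes R_u$ with $u\in\CC$ and $R_u$ regular.
\item
The eigenvalues of its monodromy around $z=0$ have modulus one. They are roots of unity if this monodromy preserves a lattice.
\end{enumerate}
\end{corollary}

\begin{proof}
By base change, $G|_x$ is the localized Laplace transform of a regular holonomic module $N_x$ on $\Af$. The stationary phase formula \cite{Mal91} gives (1).

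For (2) we can take $x$ general. The eigenvalues different from $1$ are, up to inversion, eigenvalues of the monodromy of $N_x$ at infinity \cite{Mal91}. The module $N_x$ is either supported on points or generically a classical variation. In the second case its residues are nilpotent, and these eigenvalues have modulus one by \S\ref{A:monodromy}. The last assertion is Kronecker's theorem.
\end{proof}

In particular the topological computation of Stokes matrices of \cite{DHMS20}, which is the starting point of \cite{Sab21}, applies to every fibre of such a variation.

We now consider Hodge loci, for arbitrary algebraic variations. Let $\mathbf S$ be the unit circle. An \emph{integral structure} on $V$ is a lattice $\LL_\ZZ$ in the local system $\ker\nabla$ on $X\times\mathbf S$, subject to two conditions:
\begin{itemize}
\item the complex conjugation $\kappa$ that it defines on $E$ does not depend on $z\in\mathbf S$;
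\item the flat pairing $h(s(z),s'(-z))$ takes rational values on $\LL_\ZZ$.
\end{itemize}
The first condition is the usual compatibility of the real structure with the twistor structure. As $\kappa$ commutes with $\nabla$ along $\mathbf S$, we have $\kappa Q\kappa=-Q$. A \emph{Hodge class} at $x$ is an element $e$ of $(\LL_\ZZ)_{(x,1)}\subset E_x$ such that
\begin{equation}\label{eq:Hodgeclass}
Ue=U^\dagger e=Qe=0.
\end{equation}
Equivalently, it is an integral morphism from the unit object to the fibre $V_x$.

\begin{theorem}\label{th:CDK}
Let $V$ be an algebraic variation on $X$ with an integral structure. For all $K$ and $n$, the set of points at which $V$ has at least $n$ Hodge classes $e$ with $h(e,e)\leq K$ is a closed algebraic subset of $X$. Consequently, the locus where $V$ has more Hodge classes than at a very general point is a countable union of closed algebraic subvarieties.
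\end{theorem}

\begin{lemma}\label{lem:classical}
Let $V$ be an algebraic variation. There exist a Zariski dense open subset $X^o\subset X$ and a classical subvariation $V^\cl\subset V|_{X^o}$ which contains every vector $e\in E_x$, $x\in X^o$, satisfying \eqref{eq:Hodgeclass}.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:decomposition}, we can assume that $V=V_1\otimes H$, where the harmonic bundle $\cE_1$ of $V_1$ is irreducible and $H$ is a simple constant variation. Let $G$ be the connection attached to $V$. A vector satisfying \eqref{eq:Hodgeclass} is a horizontal section of $\nabla$ on $\{x\}\times\CC_z$. It is an algebraic horizontal section of $G|_x$, because $G|_x$ is regular at $z=\infty$. As in the proof of Lemma \ref{lem:fibres}, there is a dense open subset $X^o$ over which the spaces $\Hom(\cO,G|_x)$ are the fibres of a connection $M$. If $M=0$, we take $V^\cl=0$.

Otherwise, $M$ embeds in $G_\tau=(\Xi_{1/\tau}\cE_1)^{\oplus\dim H}$ over $X^o$, for every $\tau$. The connection $\Xi_{1/\tau}\cE_1$ is simple if $\tau>0$ or $|\tau|=1$. For these $\tau$ it is a constituent of $M$, so it takes finitely many values. Using $\tau>0$, Lemma \ref{lem:G} and Proposition \ref{prop:rho}(3), we see that $\Xi_1\cE_1$ is regular, that is, $\cE_1$ is tame. Using $|\tau|=1$ and Lemma \ref{lem:Simpson}, we see that $\cE_1$ underlies a classical variation $V_0$. By Lemma \ref{lem:unique}, we have $V\simeq V_0\otimes H'$, with $H'$ constant and simple.

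Suppose that some $e\neq0$ satisfies \eqref{eq:Hodgeclass}. Write $e=\sum_ae_a\otimes f_a$, where $(e_a)$ is a basis of the fibre of $V_0$ made of eigenvectors of $Q$. Each $f_a$ is killed by the endomorphisms $U$ and $U^\dagger$ of $H'$, and each nonzero $f_a$ is an eigenvector of $Q$ with integral eigenvalue. As $H'$ is simple, it has rank one and is classical. We then take $V^\cl=V$. If there is no such $e$, we take $V^\cl=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CDK}]
Near a given point of $X$, only finitely many local sections of $\LL_\ZZ|_{z=1}$ reach a norm $\leq K$, and \eqref{eq:Hodgeclass} is a closed condition. The set in question is thus closed in the analytic topology, and it is enough to show that it is constructible. The restriction of $V$ to a smooth locally closed subvariety is algebraic. By Noetherian induction, it is enough to prove constructibility on a dense open subset of $X$. We take the subset $X^o$ of Lemma \ref{lem:classical}.

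Let $\LL'_\QQ$ be the smallest $\QQ$-local subsystem of $\LL_\QQ|_{X^o\times\{1\}}$ which contains all Hodge classes at points of $X^o$. Its complexification $\LL'_\CC$ is contained in the local system of $V^\cl$, and is generated by vectors of type $(0,0)$.

We check that $\LL'_\CC$ is a subvariation. By \cite[Prop.\,1.13]{Del87}, we have $V^\cl=\bigoplus_jS_j\otimes W_j$, where the $S_j$ are classical variations with irreducible and pairwise distinct local systems, and the $W_j$ are complex Hodge structures. The subsystem generated by a vector $e$ at $x$ is $\bigoplus_jS_j\otimes W'_j$, where $W'_j$ is the image of the contraction $S_{j,x}^\vee\to W_j$ with $e$. If $e$ has type $(0,0)$, each $W'_j$ is a Hodge substructure.

Since $\kappa Q\kappa=-Q$, the Hodge decomposition of $\LL'_\CC$ satisfies the Hodge symmetry. The horizontal section along $\mathbf S$ through $e=\sum_pe_p$ is $\sum_pz^pe_p$. The rational pairing on $\LL'_\QQ$ is therefore $\sum_p(-1)^ph(e_p,e'_p)$, which is a polarization. Thus $\LL'_\QQ\cap\LL_\ZZ$ is a polarized variation of integral Hodge structure of weight $0$, with the same Hodge classes as $V|_{X^o}$.

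By \cite[Th.\,1.1]{CDK95}, its Hodge classes with $h(e,e)\leq K$ form an algebraic variety which is finite over $X^o$. The number of points in the fibres is a constructible function on $X^o$, and this concludes the proof.
\end{proof}

\appendix
\section{A reminder on wild harmonic bundles and twistor \texorpdfstring{$\cD$}{D}-modules}\label{app}

The results below are due to Simpson, Sabbah and Mochizuki. A \emph{twistor module} on a variety $Y$ is the restriction to $Y$ of a polarizable pure wild twistor $\cD$-module on a projective compactification. Weights are normalized to $0$ by tensoring with a constant complex Hodge structure of rank one.

\subsection{Wild harmonic bundles}\label{A:wild}
See \cite[Chap.\,7, 11 and 15]{Moc11a}. A harmonic bundle $\cE$ on $Y$ is \emph{wild} if the spectral cover of $\theta$ is algebraic. There is then a normal crossing compactification on which $\cE$ is good. This means that, locally along the boundary and after ramification, $(E,\theta)$ is a sum of Higgs bundles $(E_a,\theta_a)$, indexed by a good set of irregular values, such that $\theta_a-\rd a$ has logarithmic eigenvalues. By the residues of $\cE$ we mean those of the $\theta_a-\rd a$. The harmonic bundle is \emph{tame} if all the $a$ vanish, and \emph{purely imaginary} if the eigenvalues of its residues lie in $\mathrm i\RR$.

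For $\la\in\CC^*$, the flat bundle $(E,D+\la^{-1}\theta+\la\theta^\dagger)$ has a canonical algebraic structure $\Xi_\la\cE$, with irregular values $a/\la$. It is denoted by $\mathcal{QE}^\la$ in \cite{Moc11a}. These structures form a holomorphic family $\mathcal{QE}$ over $\CC_\la$. Wildness, the purely imaginary condition and the functors $\Xi_\la$ are compatible with tensor operations and with restriction to subvarieties. For $|\tau|=1$, we have $\Xi_\la(E,D,\tau\theta,h)=\Xi_{\la/\tau}\cE$.

\subsection{Twistor modules}\label{A:twistor}
See \cite[Th.\,1.4.4 and Chap.\,19]{Moc11a}, and \cite{Moc07} for the tame case. Twistor modules form a semisimple category. Its simple objects are the minimal extensions of irreducible wild harmonic bundles on smooth locally closed subvarieties. Specialization at $z=\la$ extends $\Xi_\la$ to a functor with values in holonomic modules.

The functor $\Xi_1$ is an equivalence from purely imaginary twistor modules to semisimple holonomic modules. Under this equivalence, harmonic bundles on $Y$ correspond to connections on $Y$, and tame objects correspond to regular ones. Morphisms between harmonic bundles are the $D$-parallel maps which commute with $\theta$ and $\theta^\dagger$.

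\subsection{Integrability}\label{A:integrable}
Let $(\cE,U,Q)$ be a variation on $Y$ with $\cE$ wild. On a compactification $\overline Y$ where $\cE$ is good, the connection \eqref{eq:nabla} is meromorphic on the family $\mathcal{QE}$, including in the direction of $z$. Over $z\neq0$ it is good along the boundary, with irregular values $a/z$ \cite[\S7]{Moc11b}. The minimal extension of $\cE$ is an integrable twistor module \cite[Chap.\,10]{Moc15}. Starting from classical variations, one obtains in this way the \emph{polarized complex Hodge modules}, regarded as integrable twistor modules as in \cite{Sab18}.

By the Malgrange extension theorem of \cite{Moc25}, this meromorphic connection extends from $\overline Y\times\CC_z$ to $\overline Y\times\PP^1$, with a regular singularity along $Y\times\{z=\infty\}$. A meromorphic connection on a projective manifold is algebraic \cite{Mal96}. We thus obtain an algebraic connection $G$ on $Y\times\Gm$, whose fibre at $z$ is $\Xi_z\cE$. Its restriction to $\{y\}\times\Gm$ is regular at $z=\infty$, and has at $z=0$ the meromorphic structure defined by \eqref{eq:nabla}.

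\subsection{Laplace transformation}\label{A:Laplace}
See \cite{Sab08,Sab18} and \cite{Moc25}. Let $g$ be an invertible function on a variety $S$, let $\mathrm{pr}:S\times\Af_t\to S$ be the projection, and let $\cN$ be a tame purely imaginary twistor module on $S\times\Af$. The twist of $\cN$ by $e^{-gt/z}$, localized along $t=\infty$, is a twistor module on $S\times\PP^1$. By the decomposition theorem \cite[Chap.\,18]{Moc11a}, its direct image $\cF^g\cN$ is a purely imaginary twistor module on $S$, and by strictness
\[
\Xi_\la\cF^g\cN\simeq H^0\mathrm{pr}_+\bigl(\Xi_\la\cN\otimes\rE^{-gt/\la}\bigr).
\]
We write $\cF=\cF^1$. If $\cN$ is a polarized complex Hodge module with underlying $\cD$-module $N$, then $\cF\cN$ is integrable and polarized. After inverting $z$, its underlying module is the analytification of $\rF N|_{S\times\Gm}$, with $\tau=1/z$.

\subsection{Local monodromy}\label{A:monodromy}
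See \cite{Sim90,Moc07}. Let $\cE$ be tame, and let $|\la|=1$. The moduli of the eigenvalues of the monodromy of $\Xi_\la\cE$ around a boundary component are the numbers $\exp(4\pi\im(\alpha/\la))$, where $\alpha$ runs through the eigenvalues of the residue of $\theta$ along this component.

\end{document}
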